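# Gluck twists of roll-spun knots are standard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Gluck twist of every twist-roll spun knot is diffeomorphic to $S^4$. So are all of Gompf's twisted doubles, and the Gluck twists of all deform-spins of hyperbolic knots. We also prove that Boyle's turned 1-twisted tori are smoothly unknotted, and that Miyazawa's homotopy 4-spheres are standard. All of these follow from one unknotting theorem for tori that have been blown up once with each orientation.

## 1. Introduction

All manifolds and maps are smooth. Write $\Sigma_S$ for the Gluck twist of a 2-knot $S\subset S^4$, and $\tau^m\rho^nK$ for the $m$-twist $n$-roll spin of a knot $K\subset S^3$.

The homotopy sphere $\Sigma_S$ is known to be standard for spun knots [Gl], twist-spun knots [Gor, Pa], and knots 0-concordant to the unknot [Me]. Litherland's twist-roll spins [L] have resisted these methods, as Plotnick noted in 1984 [Pl]. Twist-roll spins of torus knots are twist spins [L], and Akbulut [A2] settled the figure-eight knot with $n=\pm1$.

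The best previous result is due to Naylor and Schwartz [NS], who settled all knots of unknotting number one. Their proof uses a theorem of [JKRS] whose proof was recently repaired by Dukes [D]. We remove the hypothesis on $K$ by a different argument.

**Theorem A.** *Let $K\subset S^3$ be any knot.*

1. *For all $m,n$, the Gluck twist of $\tau^m\rho^nK$ is diffeomorphic to $S^4$.*
2. *For all $m,n$, Gompf's twisted double $\mathcal D_{m,n}(K)$ is diffeomorphic to $S^4$.*
3. *If $K$ is hyperbolic, the Gluck twist of every deform-spin of $K$ is diffeomorphic to $S^4$.*

Part (2) answers Gompf's question about his infinite order corks [Gom], which was partially answered in [NS].

The method settles two further problems. Boyle [B] asked whether his turned 1-twisted tori $\sigma_T^{\pm1}(K)\subset S^4$ are unknotted. Juhász and Powell [JP] proved that they are topologically unknotted, which made them candidates for exotic unknotted tori. Hughes, Kim and Miller [HKM] showed that their double branched covers are standard, and left the smooth question open.

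**Theorem B.** *For every knot $K$, the tori $\sigma_T^{\pm1}(K)$ are smoothly unknotted.*

In constructing exotic projective planes in $S^4$, Miyazawa [Miy] showed that the double cover of $S^4$ branched along $\tau^0\rho^1P(-2,3,7)$ is a homotopy sphere. It becomes standard after summing with $\pm\mathbb{CP}^2$ [HKM], and it is a Gluck twist [Ku]. Whether it is standard is asked in [HKM].

**Theorem C.** *Miyazawa's homotopy sphere is diffeomorphic to $S^4$.*

These theorems have a common source. For a closed connected orientable surface $F$ in an oriented 4-manifold $X$, define the *double blow-up*
$$(X,F)^\wedge=(X,F)\,\#\,(\mathbb{CP}^2,\mathbb{CP}^1)\,\#\,(\overline{\mathbb{CP}}{}^2,\mathbb{CP}^1).$$
Let $U$ be the unknot, and let $\mathbb T=S^1\times S^1$ act coordinatewise on $S^3\subset\mathbb C^2$.

**Theorem D.** *For every knot $K$,*
$$(S^1\times S^3,S^1\times K)^\wedge\cong(S^1\times S^3,S^1\times U)^\wedge .$$
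*More generally, let $f\in\mathbb T$ have finite order, and let $K$ be an $f$-invariant knot on which $\langle f\rangle$ acts freely. Then the mapping torus of $f$ on $(S^3,K)$ has this same double blow-up.*

We do not settle the Gluck problem for arbitrary 2-knots, or for arbitrary deformations of satellite knots.

**Method.** If a disk meets a surface twice, opposite blow-ups at the two points remove the intersections without changing the framing of the disk. This allows two moves on $K$: adding two full twists to a pair of strands, and passing a pair of parallel strands through itself. The first is the 4-move, and it is an open conjecture of Nakanishi that it alone unknots every knot (see [As]).

We prove that the two moves together suffice. The effect of a crossing change depends only on the class of its guiding arc in a certain quotient of the knot group. Fitting's theorem shows that this quotient is cyclic.

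**Related ideas.** The quotient is modelled on Milnor's link group [Mil] and the Dabkowski–Sahi 4-move invariant [DS]. Lemma 2.2 is a form of a familiar principle about tori with framed compressing disks; compare [I].

Tange [T, Remark 1] and Akbulut [A1] state that knot surgery on a fibre of the achiral torus fibration of $S^4$ gives $S^4$. This is closely related to the case $n=\pm1$ of Theorem A(1). Tange's idea of combining opposite vanishing cycles with an unknotting operation is a precursor of ours. His operation uses three disjoint disks with parallel boundaries and framings $-1,1,1$. Two of these give a class of square 2, so it is not available in a homotopy sphere. We use no result of either paper.

## 2. Blow-ups and tubes

Since $F$ is connected, the two sums defining $(X,F)^\wedge$ may be taken at any two points of $F$. The orientation of $F$ is irrelevant, because complex conjugation preserves the orientation of $\mathbb{CP}^2$ and reverses that of $\mathbb{CP}^1$.

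Push a meridian of $F$ into the interior of the exterior of $F$, and surger the exterior along it. Call the result $Q_0(X,F)$ for the product framing and $Q_1(X,F)$ for the other framing.

Surgery on a meridian of the unknotted $S^2\subset S^4$ gives the pair (trivial $S^2$-bundle over $S^2$, fibre) for the product framing. For the other framing it gives (twisted bundle, fibre), which is $(S^4,S^2)^\wedge$. Hence **$Q_1(X,F)$ is the exterior of the surface in $(X,F)^\wedge$.**

**Lemma 2.1.** *The diffeomorphism type of the pair $(S^4,S)^\wedge$ determines $\Sigma_S$.*

*Proof.* Surgery on the sphere in $(S^4,S)^\wedge$ gives $Q_1(S^4,S)\cup B^3\times S^1$. This is obtained from $(S^4\setminus\nu S)\cup B^3\times S^1$ by surgery on the core of $B^3\times S^1$. The product framing would recover $S^4$. We use the other framing, which gives $\Sigma_S$. ∎

Let $A$ be a compact connected oriented surface, $d\subset\operatorname{int}A$ a disk, and $A_0=A\setminus\operatorname{int}d$. A *tube* in a compact 4-manifold $Z$ is an embedding $e:A\times D^2\to Z$ with $e^{-1}(\partial Z)=\partial A\times D^2$.

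Let $N$ be obtained from $A\times D^2$ by interior connected sums, and let $C\subset N$ be a surface disjoint from $A\times\partial D^2$. Write $Z(e)$ for the result of replacing the image of $e$ by $N$.

**Lemma 2.2.** *Suppose that $d\times\partial D^2\subset\partial N$ extends to an embedding of $d\times D^2$ in $N\setminus C$ that meets $\partial N$ nowhere else. Let $e,e'$ be tubes whose restrictions to $A_0\times D^2$ are ambient isotopic rel $\partial Z$. Then $(Z(e),C)\cong(Z(e'),C)$ rel boundary.*

*Proof.* Let $h\subset N$ be the embedded $d\times D^2$, and let $N_0=\overline{N\setminus h}$. Attaching $h$ to the exterior of the tube restores $e(d\times D^2)$. Thus
$$Z(e)\cong\overline{Z\setminus e(A_0\times D^2)}\ \cup\ N_0,$$
glued by a restriction of $e|_{A_0\times D^2}$. Apply the end of the ambient isotopy to the first piece, and the identity to $N_0\supset C$. ∎

For $A=S^1\times I$, the *spanning arc* of $e$ is $s\mapsto e(1,s,0)$. The derivative of $e$ lifts it to a path in the frame bundle of $Z$.

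**Lemma 2.3.** *Let $Z\subset X$ be a compact codimension-zero submanifold. Let $e,e':S^1\times I\times D^2\to Z$ be tubes that agree near their ends, and whose paths in the frame bundle are homotopic rel endpoints. Suppose that $F\cap Z=e(C)$, where $C\subset S^1\times I\times\operatorname{int}D^2$ meets some interior fibre $\{a\}\times D^2$ transversely in exactly two points. Put $F'=(F\setminus Z)\cup e'(C)$. Then $(X,F)^\wedge\cong(X,F')^\wedge$.*

*Proof.* Near each of the two points choose complex coordinates in which $C$ and the fibre are the axes. By conjugating a coordinate if necessary, arrange that one chart preserves orientation and the other reverses it. Blow up both origins, obtaining $N$.

The proper transform of the fibre is a disk disjoint from the proper transform of $C$. Its normal Euler number, relative to the product framing on its boundary, is $-1+1=0$. A neighbourhood of this disk is the embedding of $d\times D^2$ required in Lemma 2.2.

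A generic homotopy of arcs in a 4-manifold is an isotopy, and $\pi_1SO(3)\to\pi_1SO(4)$ is an isomorphism. So the two spanning arcs are isotopic rel ends as normally framed arcs. We may assume that $d$ misses the spanning arc. Then $A_0\times D^2$ can be shrunk, fixing a neighbourhood of its ends, into any neighbourhood of the union of its ends and the spanning arc. Uniqueness of tubular neighbourhoods and isotopy extension show that $e$ and $e'$ are ambient isotopic on $A_0\times D^2$. Apply Lemma 2.2. ∎

## 3. Band moves

Fix $f\in\mathbb T$ of order $p$, and put $\Gamma=\langle f\rangle$. Let
$$X=(\mathbb R\times S^3)/\big((s+1,x)\sim(s,fx)\big).$$
Translation in $s$ is an action of $\mathbb R/p\mathbb Z$ with orbit space $S^3/\Gamma$. Let $Y\subset S^3/\Gamma$ be the image of the points with trivial stabilizer. Over $Y$, the manifold $X$ is a principal circle bundle. The rest of $X$ consists of at most two tori.

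For a link $L\subset Y$, let $T_L\subset X$ and $\widetilde L\subset S^3$ be its preimages. Let $G(L)$ be the quotient of $\pi_1(X\setminus T_L)$ by the central subgroup generated by a free orbit. The natural map $\pi_1(Y\setminus L)\to G(L)$ is onto, and there is an exact sequence
$$1\to\pi_1(S^3\setminus\widetilde L)\to G(L)\to\Gamma\to1. \tag{1}$$

Theorems A(1), A(2) and B need only the case $f=\mathrm{id}$. In that case $Y=S^3$, $T_L=S^1\times L$, and $G(L)$ is the link group.

For knots in $Y$, write $K\sim K'$ if $(X,T_K)^\wedge\cong(X,T_{K'})^\wedge$. Write $[K]$ for the equivalence class.

A *band* on $L$ is an embedded rectangle $b\subset Y$ meeting $L$ exactly in its two ends. Let $L+b$ be the result of band surgery; no compatibility of orientations is required. If $K=L+b$ is a knot, we also call $b$ a *band of $K$*. Thus any rectangle that meets $K$ exactly in two opposite sides is a band of $K$. Let $b^+$ be $b$ with a full twist added, and put
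$$\langle b\rangle=\{[L+b],\,[L+b^+]\}.$$

**Lemma 3.1.** *Let $L+b$ be a knot, and let $b'$ be a band on $L$ that agrees with $b$ near its ends.*

*(a) If $b'$ is obtained from $b$ by isotopies, by passing the band through itself, and by inserting an even number of full twists, then $L+b\sim L+b'$.*

*(b) If the loop formed by the two cores is trivial in $G(L)$, then $\langle b\rangle=\langle b'\rangle$.*

*Proof.* Let $Z$ be the complement in $X$ of the preimage of a thin open neighbourhood of $L$. Thicken the part of $b$ outside this neighbourhood to $I\times D^2$, and trivialize the circle bundle over it. This gives a tube $e$ with
$$T_{L+b}\cap Z=e(S^1\times I\times\{\text{two points}\}).$$
Do the same for $b'$, with the same trivialization near the ends. Any lift of the core of $b'$ that has these ends can serve as its spanning arc.

Isotopies and self-passages are homotopies of framed arcs in $Y\setminus L$. They lift to homotopies of framed arcs in $Z$, with the orbit direction as the extra frame vector. A full twist changes the framing by the generator of $\pi_1SO(4)=\mathbb Z/2$. Lemma 2.3 gives (a).

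In (b), change the lift of the core of $b'$ by a multiple of the orbit so that the spanning arcs are homotopic. Their framings then match, either as they are or after adding one full twist. Apply Lemma 2.3 to $b$ and to $b^+$. ∎

## 4. A quotient of the link group

A *meridian* of $L$ is any element of $\pi_1(Y\setminus L)$ represented by a small linking circle, with either orientation and any base path. Let $R(L)$ be the quotient of $G(L)$ by the relations
$$[c^2,x]=1,\qquad [c,hch^{-1}]=1,\qquad\text{where } c=xy, \tag{2}$$
for all meridians $x,y$ and all $h\in\pi_1(Y\setminus L)$.

**Proposition 4.1.** *Lemma 3.1(b) holds with $R(L)$ in place of $G(L)$.*

*Proof.* By Lemma 3.1(b), $\langle b\rangle$ depends only on the class of the core in $G(L)$. Every homotopy class of paths with the given ends is the core of a band. It therefore suffices to show that, for arbitrary paths $u,v$, a core $uwv$ can be replaced by $uw'v$ without changing $\langle b\rangle$ in these two cases:

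- (i) $w=x$ and $w'=c^2xc^{-2}$;
- (ii) $w=c$ and $w'=(cc')c(cc')^{-1}$, where $c'$ is one of $hc^{\pm1}h^{-1}$.

The equations $w=w'$ are equivalent to (2).

Both cases use one construction. Let $\Delta$ be a disk and $\Delta\times[-1,1]\subset Y$ a cylinder, away from the ends of $b$, that meets $L$ in vertical segments. Choose a function $\theta$ that vanishes near $\pm1$ and equals $1$ on $[-\frac12,\frac12]$. Let $\psi_k$ rotate $\Delta\times\{s\}$ through the angle $2\pi k\theta(s)$, tapering to the identity in a thin collar of $\partial\Delta$. This diffeomorphism is isotopic to the identity. It inserts $k$ full twists in the strands of $L$ at one end of the cylinder and $-k$ at the other.

Suppose that $b$ visits the cylinder once, stays in $|s|<\frac12$, and follows a loop $w$ in $\Delta\setminus L$ based at $\partial\Delta$. Then $\psi_k(b)$ also stays in $|s|<\frac12$, so it misses both twisted regions. For the appropriate sense of rotation it follows $\delta^kw\delta^{-k}$, where $\delta=\partial\Delta$. If the two twisted regions can be undone by Lemma 3.1(a), we obtain
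$$L+b\ \sim\ \psi_k(L)+\psi_k(b)\ \sim\ L+\psi_k(b).$$
The same holds for $b^+$, and so $\langle b\rangle=\langle\psi_k(b)\rangle$.

*Case (i).* Represent $x$ and $y$ by lassos with disjoint embedded tails. Thicken the tails and fill in the small circles. This gives a disk $\Delta$ that meets $L$ twice, with puncture loops $x,y$ and boundary $c$.

A thin cylinder $\Omega=\Delta\times[-1,1]$ is a regular neighbourhood of an arc with endpoints on $L$. By general position $u$ and $v$ can be chosen to miss it. Take $k=2$. Each twisted region is a band with two full twists, so Lemma 3.1(a) applies.

*Case (ii).* Let $\beta\subset\Omega$ be the vertical rectangle between the two strands. Take two horizontal sections of $\Omega$, and join them by a strip outside $\Omega\cup L$ that follows $h$. The resulting disk $\Delta'$ meets $\beta$ in two arcs. The loops around these arcs are $c$ and $c'$, and $\partial\Delta'=cc'$.

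Let $\Omega'$ be a thin cylinder on $\Delta'$. As before, choose $u,v$ to miss $\Omega\cup\Omega'$. Let $b$ follow $c$ in the middle of $\Omega'$, avoiding $\beta$. Then $\beta$ is a band of $L+b$.

Apply $\psi_1$ in $\Omega'$. Each twisted region is a full twist on two ribbons, both of which are parts of $\beta$. Passing $\beta$ through itself once removes the twist between the two cores. This leaves one full twist in each ribbon, hence two in $\beta$. Again Lemma 3.1(a) applies. ∎

Call a knot $K\subset Y$ *generating* if its class generates $\Gamma$. Equivalently, $\widetilde K$ is connected. Meridians map trivially to $\Gamma$, so (1) gives a homomorphism $R(K)\to\Gamma$.

**Proposition 4.2.** *If $K$ is generating, the kernel $M$ of $R(K)\to\Gamma$ is cyclic, generated by any meridian.*

*Proof.* By (1), $M$ is a quotient of a classical knot group. It has cyclic abelianization and is generated by conjugate meridians $x=x_1,\dots,x_r$.

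Let $M_0$ be the normal subgroup of elements represented by words of even length in these generators. It is generated by the elements $c_i=xx_i$ and their conjugates $x_ix$, because
$$x_ix_j^{-1}=(x_ix)(x_jx)^{-1},\qquad x_i^{-1}x_j=c_i^{-1}c_j,\qquad x_ix_j=(x_ix)c_1^{-1}c_j .$$
By (2), the normal closure of each $c_i$ is abelian. Fitting's theorem says that a product of finitely many nilpotent normal subgroups is nilpotent. Hence $M_0$ is nilpotent.

Let $\sigma$ denote conjugation by $x$ on $B=M_0/[M_0,M_0]$. Since $x^2\in M_0$, we have $\sigma^2=1$. The relations $[c_i^2,x]=1$ give $2(\sigma-1)=0$. Therefore
$$(\sigma-1)^2=-2(\sigma-1)=0 .$$

The group $M/[M_0,M_0]$ is generated by $B$ and $x$, so its commutator subgroup $(\sigma-1)B$ is central. A nilpotent group with cyclic abelianization is cyclic. Thus $M/[M_0,M_0]$ is cyclic, and so is its subgroup $B$.

The same fact applied to $M_0$ shows that $M_0$ is cyclic. So $[M_0,M_0]=1$ and $M$ is cyclic. All the $x_i$ are then equal, and they generate $M$. ∎

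## 5. Crossing changes

Let $K$ be an oriented generating knot, with class $\kappa\in\Gamma$, and write $\Gamma$ additively. A crossing change passes through a singular knot whose two lobes have classes $g$ and $\kappa-g$. We say that it has *type* $g$, and equally that it has type $\kappa-g$.

**Proposition 5.1.** *Two crossing changes of $K$ of the same type give equivalent knots. A crossing change of type $0$ preserves $[K]$.*

*Proof.* The result of a crossing change is a band sum $(K\cup m)+b$. Here $m$ is a small meridian circle of one strand, and $b$ joins the other strand to $m$. Either strand may be chosen to carry $m$. We may assume that $m$ lies in a small ball $O$, which meets $K$ in a trivial arc and meets $b$ only in a short terminal segment.

The band and $m$ form a finger that clasps $K$. The knots with $k$ and $k+1$ half twists in $b$ differ, up to isotopy, by reversing the sign of the clasp. Reversing a clasp inserts two full twists in a pair of strands. So by Lemma 3.1(a), the class of $(K\cup m)+b$ does not depend on the twisting of $b$. In particular, $\langle b\rangle$ has only one element.

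Now take two crossing changes of the same type, with bands $b,b'$. Close each core to a loop by following $K$ in the positive direction from $m$ to the foot of the band. Choose the strands carrying $m$ so that these two loops have the same class in $\Gamma$. By sliding along $K$, arrange that the two descriptions use the same $m$ and $O$, and that the bands agree in $O$ and near their feet.

The two cores then differ by a loop in $Y\setminus(K\cup O)$ whose class in $R(K)$ lies in $M$. By Proposition 4.2, this class is a power of the meridian at the foot. Rotating the foot of $b'$ around $K$ is an isotopy of the resulting knot, and it multiplies the class by that meridian. We may therefore assume that the class is trivial in $R(K)$.

The inclusion $Y\setminus(K\cup O)\to Y\setminus K$ is a homotopy equivalence, as is the corresponding inclusion in $X$. Including instead into the complement of $K\cup m$ gives a homomorphism $G(K)\to G(K\cup m)$. It takes meridians to meridians, so it induces $R(K)\to R(K\cup m)$. The loop formed by the cores is thus trivial in $R(K\cup m)$, and Proposition 4.1 gives $\langle b\rangle=\langle b'\rangle$.

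For the last assertion, compare with the crossing change at a small Reidemeister I kink. It has type $0$ and returns $K$. ∎

If $f=\mathrm{id}$, every crossing change has type $0$. **This proves the first assertion of Theorem D.**

**Proposition 5.2.** *Every crossing change of a generating knot $K$ preserves $[K]$.*

*Proof.* Since $\kappa$ generates $\Gamma$, one of $g$ and $\kappa-g$ lies in $2\Gamma$. By Proposition 5.1, it suffices to find, for each $h\in\Gamma$, one crossing change of type $2h$ that preserves $[K]$.

Choose a band $\beta$ of $K$ whose sides $s_1,s_2$ are oriented in the same direction. Choose it so that the loop following $K$ from $s_1$ to $s_2$ and returning across $\beta$ has class $h$. Such a band is obtained by thickening an arc in the required class, adding a half twist if needed to match the directions.

Isotope $K$ so that $\beta$ crosses over itself, with the resulting loop in its core also of class $h$. Passing $\beta$ through itself there preserves $[K]$ by Lemma 3.1(a). The passage consists of four crossing changes:

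| Strands | Type |
|---|---|
| the two passes of $s_1$ | $h$ |
| the two passes of $s_2$ | $h$ |
| first pass of $s_1$, second pass of $s_2$ | $h+h=2h$ |
| second pass of $s_1$, first pass of $s_2$ | $h-h=0$ |

Perform them in the order $2h,0,h,h$, obtaining generating knots $K_1,K_2,K_3,K_4$. Proposition 5.1 gives $K_1\sim K_2$. It also gives $K_2\sim K_4$, since both arise from $K_3$ by a change of type $h$. Hence $K_1\sim K_4\sim K$. ∎

## 6. The end of the proof of Theorem D

Call a pair *standard* if its double blow-up is diffeomorphic to $(S^1\times S^3,S^1\times U)^\wedge$. We must show that $(X,T_K)$ is standard for every generating knot $K\subset Y$. By Proposition 5.2 we may change $K$ by any homotopy in $Y$.

Let $\Theta\subset S^3$ be the Clifford torus. The complement of the Hopf link, divided by $\Gamma$, is $(\Theta/\Gamma)\times\mathbb R\subset Y$. Push $K$ into this set, and let $v\in H_1(\Theta/\Gamma)\cong\mathbb Z^2$ be its class.

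The kernel $\Lambda$ of $H_1(\Theta/\Gamma)\to\Gamma$ is generated by the images of small meridians of the Hopf link. These loops are trivial in $G(L)$ whenever $\widetilde L$ misses the Hopf link. Take a band of $K$ whose sides have the same direction, and reroute it along such loops. By Lemma 3.1(b), we can change $v$ by any element of $2\Lambda$ without changing $[K]$.

Choose a basis in which $\Lambda=p\mathbb Z\oplus\mathbb Z$. We may then assume that the second coordinate of $v$ is $1$ or $2$. So $v$ is primitive or twice a primitive class.

Let $J\subset\Theta/\Gamma$ be a linear curve in that primitive class. It is generating, so $\widetilde J$ is an orbit of a circle subgroup $H\subset\mathbb T$. Since $\mathbb T$ acts freely on $\Theta$, we have $f\in H$. Choose a one-parameter subgroup $f_s$ of $H$ with $f_1=f$. The map
$$(s,x)\mapsto(e^{2\pi is},f_sx)$$
identifies $(X,T_J)$ with $(S^1\times S^3,S^1\times\widetilde J)$. If $v$ is primitive, then $K\sim J$, and the case $f=\mathrm{id}$ finishes the proof.

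Suppose that $v$ is twice the class of $J$. Then $p$ is odd. Identify a thin neighbourhood of $\widetilde J$ with $S^1\times D^2$, where $H$ acts on the first factor. After a homotopy of $K$ we may take
$$\widetilde K=\{(\zeta,z):4z^2=\zeta^p\}.$$
Under the identification above,
$$T_K=\{(u,\zeta,z):4z^2=u^j\zeta^p\}\subset S^1\times\nu\widetilde J$$
for some integer $j$. This torus meets every fibre $D^2$ transversely in two points.

Let $Z$ be $S^1$ times the complement of a small ball containing a short segment of $\nu\widetilde J$. Untying the rest of $\nu\widetilde J$ by crossing changes preserves the homotopy class of its framed core. By Lemma 2.3 we may therefore replace $\nu\widetilde J$ by an unknotted solid torus. In standard coordinates on that solid torus, the equation becomes $4z^2=u^j\zeta^k$ with $k$ odd.

Choose integers $a,b$ with $2b-ak=j$. The map $(u,\zeta,z)\mapsto(u,u^a\zeta,u^bz)$ comes from a loop in $\mathbb T$, so it extends over $S^1\times S^3$. It carries $S^1\times\{4z^2=\zeta^k\}$ to our torus. The case $f=\mathrm{id}$ again finishes the proof. ∎

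## 7. Gluck twists

Recall Litherland's construction [L]. Let $\varphi$ be a diffeomorphism of $(S^3,K)$ that is the identity on a small ball centred on $K$. In the mapping torus $(X_\varphi,T_\varphi)$, the centre of the ball traces a circle $\gamma\subset T_\varphi$. Replacing its neighbourhood $S^1\times(B^3,B^1)$ by $D^2\times(S^2,S^0)$ gives the *deform-spun knot* $(S^4,S)$.

**Lemma 7.1.** *If $(X_\varphi,T_\varphi)$ is standard, then $\Sigma_S\cong S^4$.*

*Proof.* Perform the blow-ups away from $\gamma$. The diffeomorphism to $(S^1\times S^3,S^1\times U)^\wedge$ takes $\gamma$ to a simple closed curve $\gamma'$ on the torus that generates the ambient fundamental group. Isotope $\gamma'$ along the torus, away from the two blow-up regions. Then $(S^4,S)^\wedge$ is the double blow-up of a surgery on the pair $(S^1\times S^3,S^1\times U)$ along $\gamma'$.

Take $U=S^1\times\{0\}\subset\mathbb C^2$. The diffeomorphisms $(u,z,w)\mapsto(u,u^az,u^bw)$ preserve $S^1\times U$. A suitable $a$ takes $\gamma'$ to $S^1\times\{\mathrm{pt}\}$, up to isotopy. The framings of the pair along this circle differ by $\pi_1SO(2)$, so a suitable $b$ makes the framing the product one. The surgered pair is therefore the spun unknot.

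Thus $(S^4,S)^\wedge\cong(S^4,S^2)^\wedge$. By Lemma 2.1, $\Sigma_S$ is the Gluck twist of the unknot, which is $S^4$. ∎

**Proof of Theorem A.** (1) For $\tau^m\rho^nK$, the map $\varphi$ is a product of twists in a collar of $\partial\nu K$. Rotating $\nu K$ gives an isotopy from $\varphi$ to the identity through maps that preserve $K$. So $(X_\varphi,T_\varphi)\cong(S^1\times S^3,S^1\times K)$. Apply Theorem D and Lemma 7.1.

(2) By [NS, §2], $\mathcal D_{m,n}(K)$ is $S^4$ when $m$ is even, and is the Gluck twist of the $n$-roll spin of $K$ when $m$ is odd.

(3) We may assume that $\varphi$ preserves the exterior $E(K)$. It acts trivially on $H_1(\partial E(K))$. By Mostow–Prasad rigidity, its restriction to $E(K)$ is homotopic to an isometry $f$, which has finite order. By Waldhausen [W] the two maps are isotopic.

The isometry translates the cusp torus, so it extends over $\nu K$ by rotations. Every smooth finite group action on $S^3$ is smoothly conjugate to an orthogonal action [DL], so we may take $f\in\mathbb T$. A nontrivial power of $f$ with a fixed point on $K$ would fix $K$ pointwise, making $K$ a great circle. Hence $\langle f\rangle$ acts freely on $K$.

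The mapping tori of $\varphi$ and $f$ on $E(K)$ are diffeomorphic by a map preserving the meridian. A filling by $T^2\times D^2$, together with its core, is determined by its meridian. So the two mapping torus pairs are diffeomorphic. Apply Theorem D and Lemma 7.1. ∎

## 8. Turned tori and Miyazawa's sphere

Let $\mathcal P$ be the exterior of the unknotted torus in $S^4$.

**Proposition 8.1.** *For every pair $(X,T)$ in Theorem D, both $Q_0(X,T)$ and $Q_1(X,T)$ are diffeomorphic to $\mathcal P$.*

*Proof.* First take $T=S^1\times U$. Its exterior is $S^1\times S^1\times D^2$, and we surger the second circle factor. Rotating $D^2$ once along that factor exchanges the two framings. After exchanging the circle factors, the result is $S^1\times E(U)$ surgered along $S^1\times\{\mathrm{pt}\}$. This is the exterior of the spun torus of the unknot, which is $\mathcal P$.

For general $T$, Theorem D now gives $Q_1(X,T)\cong\mathcal P$.

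For $Q_0$, identify $X$ with $S^1\times S^3$. Let $e,e':T^2\times D^2\to X$ be tubular neighbourhoods of $T$ and $S^1\times U$. Both are onto on $\pi_1$. Reparametrize them so that they preserve orientation and induce the same map on $\pi_1$. Their restrictions to a spine of the punctured torus are then isotopic. The framings along its two circles can be matched by composing $e$ with a map $T^2\to SO(2)$ that rotates $D^2$. So $e$ and $e'$ are isotopic over the punctured torus.

Let $N$ be $T^2\times D^2$ surgered along an interior meridian with the product framing. The boundary meridian of $N$ bounds a framed disk that misses $T^2\times\{0\}$. Lemma 2.2 with $Z=X$ gives $Q_0(X,T)\cong Q_0(X,S^1\times U)\cong\mathcal P$. ∎

The next fact is due to Montesinos [Mo]. We include a short proof.

**Lemma 8.2.** *If $V=\mathcal P\cup(T^2\times D^2)$ has $H_1(V)=0$, then $(V,T^2\times\{0\})$ is diffeomorphic to $S^4$ with the unknotted torus.*

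*Proof.* Let $\mathbb T$ act on $S^4\subset\mathbb C^2\times\mathbb R$. A free orbit is an unknotted torus, and $\mathcal P/\mathbb T$ is an annulus. Let $\vartheta:\mathcal P\to S^1$ be its angular coordinate.

The group $H_1(\partial\mathcal P)$ has a basis consisting of the meridian $\mu$ and two orbit circles $e_1,e_2$ that are null-homologous in $\mathcal P$. Since $H_1(V)=0$, the meridian of the filling is $\pm(\mu+ae_1+be_2)$. The diffeomorphism $x\mapsto(\vartheta(x)^a,\vartheta(x)^b)\cdot x$ of $\mathcal P$ takes $\mu$ to this curve. It therefore extends over the fillings and preserves their cores. ∎

Below, $t$ denotes the class of the circle factor in a product of $S^1$ with a 3-manifold.

**Proof of Theorem B.** Let $r_u$, for $u\in S^1$, be rotation of $S^3$ about the axis $U$. Place $K$ so that it agrees with $U$ outside a small invariant ball. Choose a point $q$ near $U$, but off $U$ and the ball. Consider the torus
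$$\{(u,r_u^{\pm1}x):x\in K\}\subset S^1\times S^3,$$
and surger the circle $S^1\times\{q\}$ to obtain $S^4$. One framing gives the $\pm1$-twist spun torus. The other gives the turned torus $\sigma_T^{\pm1}(K)$; see [B] and [HKM, §3].

The map $(u,x)\mapsto(u,r_u^{\mp1}x)$ takes the torus to $S^1\times K$. It takes the surgery circle to a circle of class $t\mu^{\mp1}$, where $\mu$ is a meridian of $K$. Choose $\alpha:E(K)\to S^1$ of degree one on $\mu$. The diffeomorphism $(u,x)\mapsto(u\alpha(x)^{\pm1},x)$ of $S^1\times E(K)$ takes this class to $\mu^{\mp1}$.

Homotopic circles in a 4-manifold are isotopic. So the exterior of $\sigma_T^{\pm1}(K)$ is $Q_0$ or $Q_1$ of $S^1\times K$, and hence is $\mathcal P$.

By Lemma 8.2, a diffeomorphism of $S^4$ takes the unknotted torus to $\sigma_T^{\pm1}(K)$. The unknotted torus is preserved by a reflection, so we may assume that this diffeomorphism preserves orientation. It is then isotopic to one that is the identity on a ball containing the unknotted torus. The two tori are therefore isotopic. ∎

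Theorem C is a special case of the following.

**Theorem 8.3.** *Let $J$ be a knot in an integral homology 3-sphere $W$. Suppose that some integral surgery on $J$ is a lens space with finite fundamental group. Then surgery on $S^1\times W$ along a circle of class $t\cdot J$ gives $S^4$, for either framing.*

*Proof.* Let $E$ be the exterior of $J$, and let $\ell$ be the lens space slope, oriented parallel to $J$. Fill $S^1\times E$ with $T^2\times D^2$ so that the new meridian is $t+\ell$. Call the result $X$ and the core torus $T$.

The classes $t$, $t+\ell$ and the meridian of $J$ form a basis of $H_1(S^1\times\partial E)$. So the circle action extends freely over $X$. Its quotient is the lens space $S^3/\Gamma$, and $T$ is the preimage of the dual knot. Since $H_1(E)=\mathbb Z$ is generated by the meridian of $J$, the dual knot generates $\Gamma$, and $H_1(X)=\mathbb Z$.

Every principal circle bundle over $S^3/\Gamma$ is flat, so $X=(S^1\times S^3)/\Gamma$ for some character $\chi:\Gamma\to S^1$. The group $\pi_1X$ is abelian, with torsion subgroup $\ker\chi$. Hence $\chi$ is injective. Therefore $(X,T)$ is the mapping torus of a generator of $\Gamma$, acting on $S^3$ and the lifted dual knot, as in Theorem D.

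By Proposition 8.1, both surgeries on $S^1\times E$ along an interior copy of $t+\ell$ give $\mathcal P$. In $S^1\times W$ this circle has class $t\cdot J$. The two manifolds in the statement are thus fillings of $\mathcal P$ with trivial first homology. Apply Lemma 8.2. ∎

**Proof of Theorem C.** Let $K=P(-2,3,7)$, let $W$ be its double branched cover, and let $J\subset W$ be the lift of $K$. Since $\det K=1$, $W$ is a homology sphere.

The 18-surgery on $K$ is a lens space [FS]. Its double cover is also a lens space, and is the filling of the exterior of $J$ along $9\widetilde\mu+\widetilde\lambda$. Here $\widetilde\mu$ and $\widetilde\lambda$ are the lifts of the doubled meridian $2\mu$ and the longitude $\lambda$ of $K$. So $J$ satisfies the hypothesis of Theorem 8.3.

The pair $(S^4,\tau^0\rho^1K)$ is obtained from $(S^1\times S^3,S^1\times K)$ by surgery along the curve $t+\lambda$, whose framing pushoff is also $t+\lambda$. This pushoff lifts to the branched cover $S^1\times W$. The cover therefore extends over the glued-in $D^2\times(S^2,S^0)$. As Kuhrman observed [Ku], Miyazawa's sphere is thus a circle surgery, namely on $S^1\times W$ along $t\cdot J$. By Theorem 8.3 it is $S^4$. ∎

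The other spheres in Miyazawa's family are connected sums of copies of this one, so they are standard too.
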